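# Classification of isotropic graded-simple Lie algebras of finite growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a graded-simple $\mathbb Z^n$-graded complex Lie algebra of finite growth which contains one homogeneous $\mathfrak{sl}_2$-triple acting locally finitely. We prove that $L$ belongs to one of three classes: multiloop algebras, loop algebras of classical Lie algebras over quantum tori, and Lie algebras of Cartan type. The rank $n$ is arbitrary. We do not assume finite generation, an invariant form, a finite root system or bounded multiplicities. For $n=1$ all graded-simple Lie algebras of finite growth were determined by O. Mathieu in 1992; that theorem is not used here.

## 1. Introduction

All vector spaces in this paper are over $\mathbb C$. A **$\mathbb Z^n$-graded Lie algebra** is a Lie algebra
$$L=\bigoplus_{g\in\mathbb Z^n}L_g,\qquad [L_g,L_{g'}]\subset L_{g+g'},\qquad \dim L_g<\infty .$$
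It is **graded-simple** if it is not abelian and has no graded ideals other than $0$ and $L$. It has **finite growth** if $\dim L_g$ is bounded by a polynomial in $|g|$.

Kac [K] began the classification of these algebras for $n=1$, and Mathieu [M1, M2] completed it. They are the finite dimensional simple Lie algebras, their twisted and untwisted loop algebras, the Witt algebra, and the four Cartan series of polynomial vector fields.

Many more examples exist for $n\ge2$, and their weight modules have been studied one family at a time. Extending Mathieu's theorem [M3] on the Virasoro algebra, Lu and Zhao [LZ] found all irreducible weight modules with finite dimensional weight spaces over the higher rank Virasoro algebras. Billig and Futorny [BF] did the same for vector fields on a torus. Behind this work lies the question of which algebras there are. As Andruskiewitsch and Mathieu [AM] note, no classification is available for $n\geq2$.

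The known results concern special classes. Osborn and Zhao [OZ] studied $\mathbb Z^2$-graded algebras containing a Virasoro algebra. Iohara and Mathieu [IM] settled the case where every $L_g$ has dimension $1$. Mathieu [M4] treated algebras satisfying a Noetherian condition. Closest to the present paper is the description of the centerless cores of extended affine Lie algebras, or Lie tori, as multiloop algebras or special linear algebras over quantum tori (see [BGK], [N], [ABFP2]). There a finite root system is one of the axioms, and the real root spaces are required to be $1$-dimensional and to come from $\mathfrak{sl}_2$-triples.

Our purpose is to treat, in every rank, all graded-simple Lie algebras of finite growth that contain a single integrable homogeneous $\mathfrak{sl}_2$-triple. We call them isotropic. This class contains every such algebra for which $L_0$ is not solvable.

Section 2 defines the three classes of algebras and states the structure theorems that we quote.

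In Section 3 we prove that an isotropic algebra is a multiloop algebra, a loop algebra of a classical Lie algebra over a quantum torus, or of Cartan type (Theorem 3.8). As in [LZ], the proof is a study of the weights of one module, here the coadjoint module $V$. We first show that the root vectors of large weight annihilate any given vector of $V$. If the associated variety of some vector is nonzero, a Bernstein inequality gives a subalgebra of finite codimension. Otherwise $V$ is integrable, and translations in a Weyl group force $L$ to have a finite $\mathbb Z$-grading.

Several of the methods have earlier sources. The coadjoint module and associated varieties were used for $n=1$ by Mathieu [M1, M2]. Lemma 3.1 adapts Joseph's proof of Bernstein's inequality (see [KL]). Lemma 3.3 uses Kac's local Lie algebras [K]. Translations of weights were used for integrable affine modules by Chari [C].

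The result has two limitations. Algebras that are not isotropic, such as the centerless higher rank Virasoro algebras themselves, are not classified here. Also, in the Cartan case we identify a completion of $L$, but we do not list the graded algebras having a given completion.

## 2. Graded-simple Lie algebras

This section fixes the terminology and records the known theorems needed later.

**Definition 2.1.** A $\mathbb Z^n$-graded Lie algebra $L$ is **isotropic** if for some $a\in\mathbb Z^n$ there are nonzero $e\in L_a$, $f\in L_{-a}$, $h\in L_0$ such that
$$[e,f]=h,\qquad [h,e]=2e,\qquad [h,f]=-2f,$$
and $\operatorname{ad}e$, $\operatorname{ad}f$ are locally nilpotent.

If $a=0$, the last condition is automatic. So $L$ is isotropic whenever $L_0$ is not solvable.

Let $\Gamma$ be a subgroup of $\mathbb Z^n$ and let $\mathfrak g$ be a Lie algebra graded by $\mathbb Z^n/\Gamma$. We call
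$$\bigoplus_{g\in\mathbb Z^n}\mathfrak g_{g+\Gamma}\otimes t^g\subset\mathfrak g\otimes\mathbb C[\mathbb Z^n]$$
a **loop algebra** of $\mathfrak g$. For $\Gamma=0$ this is $\mathfrak g$ itself. If $\mathfrak g$ is finite dimensional and simple, we call it a **multiloop algebra**.

**Theorem 2.2** ([ABFP1, Section 4 and the Correspondence Theorem]). *Every graded-simple $\mathbb Z^n$-graded Lie algebra is graded-isomorphic to a loop algebra of a simple Lie algebra with centroid $\mathbb C$.*

Let $W_m,S_m,H_m,K_m$ be the simple linearly compact Lie algebras of all, divergence free, Hamiltonian and contact formal vector fields in $m$ variables. A graded-simple algebra $L$ is **of Cartan type** if it has a homomorphism $\rho$ with dense image into one of them. Then $x\mapsto\rho(x)\otimes t^g$, $x\in L_g$, is an injective homomorphism, because its kernel is a graded ideal. If $L$ is simple, $\rho$ itself is injective.

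For example, let $G\simeq\mathbb Z^k$ be a nonzero subgroup of $\mathbb C$, and let $\mathcal O=\mathbb C[G][x_1,\dots,x_b]$ with $b\ge2$. Let $\partial$ be the derivation with $\partial t^a=at^a$ and $\partial x_i=0$. Then
$$\mathcal O\partial\oplus\mathcal O\partial_{x_1}\oplus\cdots\oplus\mathcal O\partial_{x_b}$$
is isotropic and of Cartan type. It contains the centerless rank $k$ Virasoro algebra $\mathbb C[G]\partial$. Its components for the grading by $G$ and the total polynomial degree have unbounded dimension.

**Theorem 2.3** ([G1], [G2]). *A perfect Lie algebra with a proper subalgebra of finite codimension has a homomorphism with dense image into a finite dimensional simple Lie algebra or into one of $W_m,S_m,H_m,K_m$.*

To obtain this form of the statement, complete the algebra along the filtration defined by the subalgebra. The Jordan–Hölder theorem of [G1] gives a nonzero quotient of the completion which is abelian or topologically simple, and perfectness excludes the first case. The simple linearly compact Lie algebras are given by Cartan's list [G2].

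For an associative algebra $R$ with involution $*$, write $K=\{x\in R\mid x^*=-x\}$. We consider the Lie algebras
$$\tilde{\mathfrak g}=[R,R]\quad\text{(no involution)},\qquad \tilde{\mathfrak g}=[K,K].\tag{2.1}$$
The center of $R$ is denoted by $Z$. A **quantum torus** is a twisted group algebra of a free abelian group of finite rank. If $R=M_r(A)$ for a quantum torus $A$, we call the algebras (2.1) **classical Lie algebras over $A$**.

**Theorem 2.4** ([Z]). *Let $\mathfrak g$ be an infinite dimensional simple Lie algebra with centroid $\mathbb C$. Suppose that $\mathfrak g$ has a nontrivial $\mathbb Z$-grading with finitely many nonzero components. Then one of the following holds.*

*a) There is a simple associative algebra $R$ with a finite $\mathbb Z$-grading such that $\mathfrak g$ is graded-isomorphic to $\tilde{\mathfrak g}/(\tilde{\mathfrak g}\cap Z)$, with $\tilde{\mathfrak g}$ as in (2.1).*

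*b) $\mathfrak g$ is the Tits–Kantor–Koecher algebra of the Jordan algebra of a nondegenerate symmetric bilinear form.*

In case b), $\mathfrak g$ is a finitary orthogonal algebra. So it is again $[K,K]$, for the simple algebra $R$ of finite rank operators having adjoints. In both cases $R$ has centroid $\mathbb C$, since $\mathfrak g$ does.

**Theorem 2.5** ([H], [BBCM]). *Let $R$ be an infinite dimensional simple associative algebra with centroid $\mathbb C$, and let $\tilde{\mathfrak g}$ be as in (2.1). Then $\tilde{\mathfrak g}$ is perfect and generates $R$. Every derivation of $\tilde{\mathfrak g}/(\tilde{\mathfrak g}\cap Z)$ is induced by a derivation of $R$.*

We also use the fact that a finite dimensional Lie algebra graded by a torsion free abelian group has a graded Levi subalgebra [Mo].

## 3. Classification of isotropic algebras

We start with two lemmas on arbitrary Lie algebras. Let $U_m$ be the span in $U(\mathfrak g)$ of the products of at most $m$ elements of $\mathfrak g$. For a finite set $X\subset\mathfrak g$, let $X^{\le k}$ be the span of the products of at most $k$ elements of $X$.

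**Lemma 3.1.** *Let $\mathfrak g$ be a perfect Lie algebra of countable dimension, and let $v$ be a vector in a $\mathfrak g$-module. Suppose that there is an integer $D$ such that*
$$\dim X^{\le k}v=O(k^D)\quad\text{for every finite set }X\subset\mathfrak g.\tag{3.1}$$
*If some $x\in\mathfrak g$ satisfies $x^mv\notin U_{m-1}v$ for all $m\ge1$, then $\mathfrak g$ has a proper subalgebra of finite codimension.*

*Proof.* Let $J\subset S(\mathfrak g)$ be the ideal spanned by the symbols of the elements of $U(\mathfrak g)$ annihilating $v$. It contains no power of $x$. So $(S(\mathfrak g)/J)[x^{-1}]$ is a nonzero commutative algebra of countable dimension, and it has a homomorphism to $\mathbb C$. This gives a nonzero point $\eta\in\mathfrak g^*$ at which $J$ vanishes.

It suffices to show that the form $\eta([\cdot,\cdot])$ has finite rank. Its kernel is then a subalgebra of finite codimension, which is proper because $\mathfrak g$ is perfect.

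Suppose that the rank is infinite, and fix $N>2D$. We can choose $x_1,\dots,x_N\in\ker\eta$ and $y_1,\dots,y_N\in\mathfrak g$ with $\eta([y_i,x_j])=\delta_{ij}$. Let $X$ be the set of these elements, and put $V_k=X^{\le k}v$.

Consider a nonzero element $F=\sum_a c_ax_1^{a_1}\cdots x_N^{a_N}$ of degree $j\le k$. Choose $a$ with $a_1+\dots+a_N=j$ and $c_a\ne0$, and put
$$u=(\operatorname{ad}y_1)^{a_1}\cdots(\operatorname{ad}y_N)^{a_N}F\in U_j .$$
Evaluate the degree $j$ symbol of $u$ at $\eta$. As $\eta(x_i)=0$, a term survives only if each of its $j$ factors receives exactly one of the $j$ derivations. So the value is $a_1!\cdots a_N!\,c_a\ne0$, and therefore $uv\neq0$.

Expanding the commutators in $u$, we see that $FV_k\ne0$. Thus the span of the monomials $x_1^{a_1}\cdots x_N^{a_N}$ of degree at most $k$ embeds in $\operatorname{Hom}(V_k,V_{2k})$. This gives $\binom{k+N}{N}=O(k^{2D})$, a contradiction. $\square$

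**Lemma 3.2.** *Let $\mathfrak g=\bigoplus_{i\in\mathbb Z}\mathfrak g^i$ be a graded Lie algebra, with components of any dimension. Let $v$ be a homogeneous vector in a graded module, and suppose that $\mathfrak g^iv=0$ for $i>C$, where $C\ge1$. Suppose also that for each $x\in\mathfrak g$ there is $m\geq1$ with $x^mv\in U_{m-1}v$. Then, for every finite set of homogeneous elements of positive degree, all sufficiently long products of them annihilate $v$.*

*Proof.* The ideal $\mathfrak g^{>C}$ of $\mathfrak g^{>0}$ annihilates $U(\mathfrak g^{>0})v$. We prove the assertion for elements of degree at least $c$, by downward induction on $c\geq1$. It is clear for $c>C$. Let $c\le C$, and assume it for $c+1$.

**Claim.** *Each $z\in\mathfrak g^c$ has a power which annihilates $v$.*

*Proof of Claim.* Write $z^mv=uv$, with $u\in U_{m-1}$ of degree $mc$. Choose a finite set $X$ of homogeneous elements such that $z\in X$ and $u\in X^{\le m-1}$. Let $U(p,q)$ be the span of the products of at most $p$ Lie monomials in $X$ whose lengths add up to at most $q$. For $w\in U(p,q)$ we have
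$$z^mwv=wuv+\sum_{j=1}^m\binom mj\big((\operatorname{ad}z)^jw\big)z^{m-j}v\ \in\ U(p+m-1,q+m)v .$$
Hence $z^{mk}v\in U((m-1)k,mk)v$ for all $k$.

Interchanging two adjacent factors creates a term with fewer factors and the same total length. So $z^{mk}v$ is a combination of vectors $w_1\cdots w_pv$, where the $w_i$ are Lie monomials, $p\le(m-1)k$, the total length is at most $mk$, and the total degree is $mkc$. Moreover we may prescribe the order of the factors. Call a factor short if its length is at most $2mC$. From left to right, we place the factors of degree at most $c$, then the non-short factors of degree greater than $c$, and then the short factors of degree greater than $c$.

Suppose that such a vector is nonzero. Then all its factors have degree at most $C$. If $s$ of them have degree greater than $c$, then $mkc\le(m-1)kc+sC$, so $s\ge k/C$. At most $k/(2C)$ factors are not short. Thus the product ends with at least $k/(2C)$ short factors of degree greater than $c$. These belong to a finite set independent of $k$. For large $k$ this contradicts the inductive hypothesis, and the Claim follows.

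Now take finitely many homogeneous elements of degree at least $c$. Modulo $\mathfrak g^{>C}$ they generate a finite dimensional graded Lie algebra $\mathfrak a$. Each homogeneous element of $\mathfrak a$ has a power annihilating $v$. The associated graded module of $U(\mathfrak a)v$ is therefore a cyclic $S(\mathfrak a)$-module annihilated by powers of the elements of a basis. So $U(\mathfrak a)v$ is finite dimensional, its degrees are bounded, and long products annihilate $v$. $\square$

**For the rest of the paper, $L$ is an isotropic graded-simple $\mathbb Z^n$-graded Lie algebra of finite growth.** Let $V=\bigoplus_g(L_g)^*$ be its coadjoint module. The only graded submodules of $V$ are $0$ and $V$. By finite growth, there is one integer $D$ for which (3.1) holds for every vector of $L$ and of $V$.

We first adjust the grading. Let $e,h,f,a$ be as in Definition 2.1. Then $L$ is a sum of finite dimensional $\mathfrak{sl}_2$-modules. Give the $w$-eigenspace of $\operatorname{ad}h$ in $L_g$ the new degree $2g-wa$. The triple now has degree $0$. Each new component is a sum of finite dimensional $\mathfrak{sl}_2$-modules with finite dimensional weight spaces, so it is finite dimensional. The graded ideals and the module $V$ are unchanged. We use this grading from now on, and we use finite growth only through (3.1).

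Thus $L_0$ is not solvable. Fix a Cartan subalgebra $\mathfrak h$ of $L_0$, and decompose each $L_g$ into generalized eigenspaces of $\mathfrak h$. We get
$$L=\bigoplus_{\mu\in Q}L(\mu),\qquad L(0)=\mathfrak h,\qquad V(\mu)=L(-\mu)^*,$$
where $Q\subset\mathbb Z^n\times\mathfrak h^*$ is the group generated by the roots, that is, by the $\mu$ with $L(\mu)\neq0$. We write $\bar\mu\in\mathbb Z^n$ for the first component of $\mu$, and $\mu(t)$ for the value of its second component at $t\in\mathfrak h$. Let $E\subset\mathfrak h^*=V(0)$ be the span of the second components of the roots.

Let $\mathfrak r$ be the radical of $L_0$. The image of $\mathfrak h$ is a Cartan subalgebra of $L_0/\mathfrak r$. Choose a root $\mathfrak{sl}_2$-triple of $L_0/\mathfrak r$ and lift it to a $Q$-graded Levi subalgebra of $L_0$. We replace our triple by this one, so that
$$e\in L(\alpha),\qquad f\in L(-\alpha),\qquad h\in\mathfrak h,\qquad\bar\alpha=0 .$$
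Composing $L\to L_0\to L_0/\mathfrak r$ with the orthogonal projection for the Killing form gives an $\mathfrak{sl}_2$-equivariant map $\pi:L\to\mathfrak{sl}_2$. It satisfies $\alpha(t)=\alpha(\pi t)$ for $t\in\mathfrak h$.

Let $L^i$ and $V^i$, $i\in\mathbb Z$, be the eigenspaces of $h$. Their elements are said to have **weight** $i$.

**Lemma 3.3.** *For each $v\in V$ we have $L^iv=0$ for all sufficiently large $|i|$.*

*Proof.* The vectors with this property form a graded submodule. So it is enough to treat the functional $\alpha\in V(0)$. We must bound $|\delta(h)|$ for those $\delta\in Q$ which satisfy
$$\alpha\big([L(\delta),L(-\delta)]\big)\ne0.\tag{3.2}$$
Only finitely many roots have $\bar\delta=0$. Fix $\delta$ satisfying (3.2) with $\bar\delta\ne0$.

**Claim 1.** *There are at least $|\delta(h)|$ integers $k$ such that $\delta+k\alpha$ satisfies (3.2).*

*Proof of Claim 1.* Decompose $\bigoplus_kL(\delta+k\alpha)$ and $\bigoplus_kL(-\delta+k\alpha)$ into irreducible $\mathfrak{sl}_2$-modules. By (3.2), the map $\pi([\cdot,\cdot])$ is nonzero on a pair of summands with highest weights $m,m'\ge|\delta(h)|$.

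Realize these modules as the spaces $P_m,P_{m'}$ of homogeneous polynomials in two variables $\xi_1,\xi_2$. By self-duality, our map corresponds to a nonzero equivariant map $\mathfrak{sl}_2\otimes P_m\to P_{m'}$. Such a map exists only if $m'$ is $m+2$, $m$ or $m-2$, and it is unique up to a scalar. In these cases $h$ acts as multiplication by $\xi_1\xi_2$, as $\xi_1\partial_1-\xi_2\partial_2$, and as $\partial_1\partial_2$, respectively. Each operator is nonzero on every weight space of $P_m$ whose weight $w$ satisfies $0<|w|\le\min(m,m')$. This proves Claim 1.

Choose $b\geq1$ such that $L(k\alpha)=0$ for $|k|\ge b$. By Claim 1, there are at least $|\delta(h)|/b$ elements $\delta_i=\delta+k_i\alpha$ satisfying (3.2), with $|k_i-k_j|\ge b$ for $i\ne j$. Then $[L(\delta_i),L(-\delta_j)]=0$ for $i\ne j$.

Put $\mathfrak h_0=\{t\in\mathfrak h\mid\alpha(t)=\delta(t)=0\}$. Choose $\mathfrak h$-submodules $X_i\subset L(\delta_i)$ and $Y_i\subset L(-\delta_i)$ with $[X_i,Y_i]\not\subset\mathfrak h_0$ and with $\dim X_i+\dim Y_i$ minimal. By Lie's theorem they have $\mathfrak h$-submodules $X_i^0,Y_i^0$ of codimension $1$. Minimality gives
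$$[X_i^0,Y_i]+[X_i,Y_i^0]\subset\mathfrak h_0 .$$
We also have $[\mathfrak h_0,X_i]\subset X_i^0$, $[\mathfrak h_0,Y_i]\subset Y_i^0$ and $[\mathfrak h,\mathfrak h]\subset\mathfrak h_0$.

Let $\mathfrak n_+$ and $\mathfrak n_-$ be the subalgebras generated by the $X_i$ and by the $Y_i$. Then $H=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ is a subalgebra; the sum is direct because $\bar\delta\ne0$. Let $I_+$ and $I_-$ be the ideals of $\mathfrak n_+$ and $\mathfrak n_-$ generated by the $X_i^0$ and by the $Y_i^0$. The inclusions above and the Jacobi identity show, by induction on length, that $I=I_-\oplus\mathfrak h_0\oplus I_+$ is an ideal of $H$.

In $H/I$ the images of $X_i$ and $Y_i$ are $1$-dimensional. Let $x_i,y_i$ span them, and put $t_i=[x_i,y_i]$. Then $[x_i,y_j]=0$ for $i\ne j$, and
$$[t_i,x_j]=a_{ij}x_j,\qquad a_{ij}=a_{ii}+(k_j-k_i)\alpha(t_i),\qquad (a_{ii},\alpha(t_i))\ne(0,0).$$
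Rescale so that each $a_{ii}$ is $2$ or $0$. Choose a sign $\epsilon$ such that $\epsilon\operatorname{Re}\alpha(t_i)\ge0$ for at least half of the indices with $a_{ii}=2$, and discard the other indices with $a_{ii}=2$. When $a_{ii}=0$, rescale so that $\alpha(t_i)=\epsilon$. Number the remaining indices $1,\dots,N$ so that $\epsilon k_i$ increases. Then
$$N\ge\frac{|\delta(h)|}{2b},\qquad \operatorname{Re}a_{ij}>0\quad\text{for }j>i.\tag{3.3}$$

**Claim 2.** *The elements $w_l=(\operatorname{ad}x_1)^{l_1}\cdots(\operatorname{ad}x_{N-1})^{l_{N-1}}x_N$, $l\in\mathbb Z_{\ge0}^{N-1}$, are linearly independent.*

*Proof of Claim 2.* Let $w$ be a Lie monomial in $x_{i+1},\dots,x_N$. Then $[y_i,w]=0$ and $[t_i,w]=\lambda w$ with $\operatorname{Re}\lambda>0$. Therefore
$$(\operatorname{ad}y_i)^k(\operatorname{ad}x_i)^kw=(-1)^kk!\prod_{s=0}^{k-1}\Big(\lambda+\frac{s\,a_{ii}}2\Big)\,w,$$
and the scalar is nonzero. So the operator $(\operatorname{ad}y_{N-1})^{l_{N-1}}\cdots(\operatorname{ad}y_1)^{l_1}$ sends $w_l$ to a nonzero multiple of $x_N$. It annihilates $w_{l'}$ whenever $l'$ precedes $l$ lexicographically. This proves Claim 2.

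By Claim 2 and (3.1) we have $N-1\le D$. Now (3.3) gives $|\delta(h)|\le2b(D+1)$. $\square$

Put
$$\Sigma=\{\delta\in Q\mid L(\delta)E\ne0\}=\{\delta\in Q\mid\lambda([L(\delta),L(-\delta)])\ne0\text{ for some }\lambda\in E\}.$$
Then $\alpha\in\Sigma=-\Sigma$. By Lemma 3.3 there is an integer $C$ such that
$$|\delta(h)|\le C\quad\text{for all }\delta\in\Sigma.\tag{3.4}$$
Since $V=U(L)E$, the PBW theorem shows that $\Sigma$ generates $Q$. Let $\Sigma^+=\{\delta\in\Sigma\mid\delta(h)>0\}$.

Call an automorphism $s$ of $Q$ **realized** if some automorphism $\theta$ of $L$ satisfies $\theta L(\mu)=L(s\mu)$ for all $\mu$. Such a $\theta$ preserves $\mathfrak h$ and permutes the functionals on $\mathfrak h$ defined by the roots. Hence its action on $V$ preserves $E$, and $s\Sigma=\Sigma$.

In the next three lemmas we assume the following condition.

**(N)** *Let $v\in V$, and let $X\subset L$ be a finite set of elements which all have positive weight or all have negative weight. Then all sufficiently long products of elements of $X$ annihilate $v$.*

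**Lemma 3.4.** *Assume (N). For each $\delta\in\Sigma^+$ there is $h_\delta\in\mathfrak h$ such that $\delta(h_\delta)=2$, $\mu(h_\delta)\in\mathbb Z$ for all $\mu\in Q$, and the reflection $s_\delta(\mu)=\mu-\mu(h_\delta)\delta$ is realized.*

*Proof.* Let $\mathfrak a=\bigoplus_{k\in\mathbb Z}L(k\delta)=\mathfrak a_-\oplus\mathfrak h\oplus\mathfrak a_+$. For $v\in V$, Lemma 3.3 shows that $\mathfrak a_\pm$ acts on $U(\mathfrak a_\pm)v$ through a finite dimensional quotient. By (N), the spaces $U(\mathfrak a_\pm)v$ are finite dimensional. Hence so is $U(\mathfrak a)v$.

Choose $x\in L(\delta)$, $y\in L(-\delta)$ and a root $\mu$ such that $t=[x,y]$ satisfies $\mu(t)\ne0$. Let $0\ne v\in V(-\mu)$. The trace of $t$ on $U(\mathfrak a)v$ is zero, and its eigenvalues have the form $-\mu(t)+k\delta(t)$. Thus $\delta(t)\ne0$.

Next we show that $\mathfrak a$ is finite dimensional. Let $M=\bigoplus_k M_k$ be a finite dimensional graded subquotient of the $\mathfrak a$-module $\bigoplus_kV(k\delta)$, and suppose that $M_0=0$. Then $\bigoplus_{k>0}M_k$ is stable under $x$ and $y$. The trace of $t$ on it is both $0$ and $\delta(t)\sum_{k>0}k\dim M_k$, so this space vanishes. The same holds for $k<0$, and $M=0$. Consequently every finite dimensional graded submodule of $\bigoplus_kV(k\delta)$ has graded length at most $\dim\mathfrak h$. The module is the union of these submodules, so it is finite dimensional. Hence so is $\mathfrak a$.

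The algebra $\mathfrak a$ is not solvable, since $t\in[\mathfrak a,\mathfrak a]$ has the nonzero eigenvalue $\delta(t)$. A graded Levi subalgebra is therefore nonzero, and it is not contained in $\mathfrak h$. The graded Jacobson–Morozov theorem gives an $\mathfrak{sl}_2$-triple
$$e'\in L(k\delta),\qquad h'\in\mathfrak h,\qquad f'\in L(-k\delta),\qquad k\ne0 .$$
It acts locally finitely on $V$. Each string $\bigoplus_jV(\mu+jk\delta)$ has finite dimensional $h'$-weight spaces, so it is finite dimensional. The same is then true of the strings in $L$. The automorphism $\exp(\operatorname{ad}e')\exp(-\operatorname{ad}f')\exp(\operatorname{ad}e')$ maps $L(\mu)$ onto $L(\mu-\mu(h')k\delta)$. We take $h_\delta=kh'$. $\square$

For $\delta=\alpha$ we take $h_\alpha=h$. Write $L^i_g=L^i\cap L_g$.

**Lemma 3.5.** *Assume (N). There is a subgroup $\Lambda\subset\mathbb Z^n$ with the following properties.*

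*a) The degrees $\bar\delta$, $\delta\in\Sigma^+$, lie in finitely many cosets of $\Lambda$.*

*b) For each $\gamma\in\Lambda$ there is an automorphism $T_\gamma$ of $L$ such that $T_\gamma L^i_g=L^i_{g+i\gamma}$ for all $i,g$, and whose action on $V$ preserves $E$.*

*Proof.* Let $\delta\in\Sigma^+$ and $\mu\in\Sigma$. Applying (3.4) to $\mu$ and $s_\delta\mu$ gives $|\mu(h_\delta)|\le2C$. The function $\varphi_\delta:\mu\mapsto\mu(h_\delta)$ on $Q$ is determined by its values on a finite subset of $\Sigma$ whose second components span $E$. These values are integers, so only finitely many functions $\varphi_\delta$ occur.

We also have $\varphi_\delta(\alpha)\ne0$. Otherwise $(-s_\alpha s_\delta)^k\delta=\delta-k\delta(h)\alpha$ would belong to $\Sigma$ for all $k$, contrary to (3.4).

Divide $\Sigma^+$ into finitely many classes according to the pair $(\varphi_\delta,\delta(h))$. Let $\delta,\delta'$ be in one class, and put $\varphi=\varphi_\delta$ and $\gamma=\delta-\delta'$. Then $\varphi(\gamma)=\gamma(h)=0$. For $\tau=s_\delta s_{\delta'}$ we compute
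$$\tau(\mu)=\mu+\varphi(\mu)\gamma,\qquad s_\alpha\tau s_\alpha(\mu)=\mu+\big(\varphi(\mu)-\mu(h)\varphi(\alpha)\big)\gamma .$$
Hence the map $\mu\mapsto\mu+\mu(h)\varphi(\alpha)\gamma$ is realized.

Let $Q'$ be the group generated by all these differences $\gamma$, and put $r=(2C)!$. Since $0<|\varphi(\alpha)|\le2C$, the map $\mu\mapsto\mu+\mu(h)\gamma$ is realized for every $\gamma\in rQ'$. Let $\Lambda$ be the image of $rQ'$ in $\mathbb Z^n$. Then b) holds. Also $\Lambda$ has finite index in the image of $Q'$, and each class lies in one coset of $Q'$. This gives a). $\square$

**Lemma 3.6.** *Assume (N). Then $L^i=0$ for all sufficiently large $|i|$.*

*Proof.* Put $F=U(L^{>0})E$ and $M=L^{>0}E$. Both spaces are stable under the $T_\gamma$. By (3.4), the weights of $M$ lie in $[1,C]$, and $L^{>C}F=0$.

By the PBW theorem, a degree occurring in $F^w$ is a sum of at most $w$ degrees $\bar\delta$ with $\delta\in\Sigma^+$. For fixed $w>0$, these degrees lie in finitely many cosets of $w\Lambda$, by Lemma 3.5 a). So they form finitely many orbits under the $T_\gamma$.

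In this proof all elements are homogeneous for both degree and weight. If $z$ has degree $g$ and weight $i>0$, we call $\sigma(z)=g/i\in\mathbb Q^n$ its slope. The automorphism $T_\gamma$ adds $\gamma$ to every slope. We use the Euclidean norm on $\mathbb Q^n$.

**Claim 1.** *There is a constant $\kappa$ with the following property. Let $1\le i,w\le C$, $x\in L^i$ and $u\in M^w$. Then $xu$ is a combination of products $x'u'$ of the same total degree, where $x'\in L^i$, $u'\in M^w$ and $|\sigma(x')-\sigma(u')|\le\kappa$.*

*Proof of Claim 1.* For fixed $i$, $w$ and total degree, the products span a finite dimensional space. So finitely many of them span it. Up to the $T_\gamma$, only finitely many total degrees give a nonzero space, and the $T_\gamma$ preserve differences of slopes. Claim 1 follows.

The part of $F$ of positive weight is spanned by the monomials
$$x_1\cdots x_ku,\qquad x_j\in L^{i_j},\quad u\in M^w,\quad 1\le i_j,w\le C.\tag{3.5}$$
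Call such a monomial balanced if $|\sigma(x_j)-\sigma(u)|\le\kappa$ for all $j$.

**Claim 2.** *The balanced monomials span the part of $F$ of positive weight.*

*Proof of Claim 2.* Attach to (3.5) the number
$$\Phi=\sum_ji_j|\sigma(x_j)|^2+w|\sigma(u)|^2\in\frac1{C!}\,\mathbb Z_{\ge0}.$$
We use induction on $k$, and for fixed $k$ induction on $\Phi$. Suppose that $|\sigma(x_j)-\sigma(u)|>\kappa$. Modulo monomials with fewer factors, we may move $x_j$ next to $u$. Then apply Claim 1 to $x_ju$. The total degree of these two factors is unchanged, so the identity
$$i|\sigma|^2+w|\sigma'|^2=\frac{|i\sigma+w\sigma'|^2+iw|\sigma-\sigma'|^2}{i+w}$$
shows that $\Phi$ strictly decreases in each resulting term. This proves Claim 2.

Applying a suitable $T_\gamma$ to a balanced monomial, we may assume that the degree of $u$ lies in a fixed finite set. The slopes of the $x_j$ are then bounded, and so are their degrees. Thus $u$ lies in a fixed finite dimensional subspace of $V$, and the $x_j$ lie in a fixed finite dimensional subspace of $L^{>0}$. By (N), the monomial vanishes once $k$ exceeds a constant.

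Therefore the weights of $F$ are bounded. As $V=U(L^{\le0})F$, the weights of $V$ are bounded above. They are symmetric about $0$ by $\mathfrak{sl}_2$-theory, and the lemma follows. $\square$

In the next lemma (N) is not assumed.

**Lemma 3.7.** *Suppose that $L^i=0$ for all sufficiently large $|i|$. Then $L$ is a multiloop algebra, or a loop algebra of a classical Lie algebra over a simple quantum torus. In both cases the dimensions of the $L_g$ are bounded.*

*Proof.* By Theorem 2.2, $L$ is a loop algebra of a simple Lie algebra $\mathfrak g$ with centroid $\mathbb C$. We may assume that $\dim\mathfrak g=\infty$. Factoring out the torsion of the grading group, we get a $\mathbb Z^k$-grading of $\mathfrak g$ with finite dimensional components. Below, degrees refer to this grading.

The algebra $\mathfrak g$ is a quotient of $L$ and contains the triple $e,h,f$ in degree $0$. The eigenspaces of $\operatorname{ad}h$ form a nontrivial finite $\mathbb Z$-grading. By Theorem 2.4, we have $\mathfrak g=\tilde{\mathfrak g}/(\tilde{\mathfrak g}\cap Z)$, with $R$ simple, $\dim Z\le1$, and $\tilde{\mathfrak g}$ as in (2.1).

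By Theorem 2.5, the $k$ degree derivations of $\mathfrak g$ lift to $R$. The bracket of lifts of two homogeneous elements of $\mathfrak g$ is a common eigenvector of the lifted derivations. These brackets span $\tilde{\mathfrak g}$ and generate $R$. So $R$ is graded by $\mathbb Z^k$, the involution (if present) preserves degrees, and $\tilde{\mathfrak g}$ has finite dimensional components.

Lift the triple to a triple in $\tilde{\mathfrak g}_0$, and keep its name. The elements $e,f$ are nilpotent in $R$. This follows from the finite grading of $R$ in case a) of Theorem 2.4, and from finite rank in case b). Hence they generate a finite dimensional semisimple subalgebra of $R_0$. Let $j>0$ be the largest eigenvalue of $h$, and let $p,q\in R_0$ be the spectral idempotents for $j$ and $-j$. The algebra $B=qRq$ is simple with identity $q$. Left multiplication by $e^j$ is a degree preserving bijection $B\to pRq$.

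**Claim 1.** *The spaces $Rq$ and $qR$ have finite dimensional components.*

*Proof of Claim 1.* By symmetry it suffices to treat $Rq$. All eigenvalues of $\operatorname{ad}h$ on $(1-q)Rq$ are nonzero. If $\tilde{\mathfrak g}=[R,R]$, this space therefore lies in $\tilde{\mathfrak g}$. It contains $pRq\simeq B$, and we are done.

Let $\tilde{\mathfrak g}=[K,K]$. Then $q^*=p$. The map $x\mapsto x-x^*$ embeds $(1-p-q)Rq$ in $[h,K]\subset\tilde{\mathfrak g}$. It remains to treat $pRq\simeq B$. If $B$ is commutative, it is a field of countable dimension over $\mathbb C$, so $B=\mathbb C$.

Otherwise we can write $q=\sum_ib_i[y_1,y_2]b_i'$ with homogeneous elements of $B$. For $y$ in the finite set $\{q,b_i,y_1,y_2,y_1y_2\}$, consider the homogeneous map
$$pRq\to K\cap pRq\subset\tilde{\mathfrak g},\qquad x\mapsto xy-(xy)^* .$$
If all these maps annihilate $x$, then $x=x^*$ and $xy=y^*x$ for these $y$. Thus $xy_1y_2=y_2^*y_1^*x=xy_2y_1$, and
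$$x=xq=\sum_ib_i^*\,x[y_1,y_2]\,b_i'=0 .$$
So the maps are jointly injective. This proves Claim 1.

Choose a primitive idempotent $\varepsilon$ of the finite dimensional algebra $B_0$, and put $A=\varepsilon R\varepsilon$. Then $A$ is simple and $A_0$ is local. Let $x\in A$ be nonzero and homogeneous. By simplicity, some product $axb$ of degree $0$, with $a,b$ homogeneous, is invertible in $A_0$. We may assume that $axb=\varepsilon$. Then $xba$ and $bax$ are nonzero idempotents of $A_0$, so both equal $\varepsilon$. Thus $x$ is invertible. It follows that $A_0=\mathbb C\varepsilon$, and that $A$ is a quantum torus whose support is a subgroup $S\subset\mathbb Z^k$.

Put $P=R\varepsilon$ and $P'=\varepsilon R$. Simplicity gives $R=PP'$ and shows that the product $P'\times P\to A$ is nondegenerate. For a coset $c\in\mathbb Z^k/S$, let $P_c$ and $P'_c$ be the sums of the components with degrees in $c$. By Claim 1 these are free $A$-modules of finite rank. The module $P_c$ is dual to $P'_{-c}$ and orthogonal to the other summands of $P'$.

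Choose a basis of each $P_c$ in a single degree, and take the dual bases. They identify $R$ with an algebra of finitary matrices over $A$. Moreover $R_0$ is a direct sum of matrix algebras over $\mathbb C$, one for each $c$ with $P_c\ne0$. Let $\varepsilon_c$ be their identity elements. The support of $\varepsilon_cR\varepsilon_{c'}$ is the coset $c-c'$.

**Claim 2.** *Only finitely many $P_c$ are nonzero.*

*Proof of Claim 2.* Suppose the contrary. For distinct $c,c'$ which occur, choose matrix units $x\in\varepsilon_cR\varepsilon_{c'}$ and $y\in\varepsilon_{c'}R\varepsilon_c$ of opposite degrees, with $xy\ne0$.

If $\tilde{\mathfrak g}=[R,R]$, then $[x,y]\in\tilde{\mathfrak g}_0$ has a nonzero component in the block of $\varepsilon_c$. This holds for infinitely many $c$, contrary to $\dim\tilde{\mathfrak g}_0<\infty$.

If $\tilde{\mathfrak g}=[K,K]$, the involution permutes the blocks, say $\varepsilon_c^*=\varepsilon_{c^*}$. Comparing the supports of $\varepsilon_cR\varepsilon_{c'}$ and of its image shows that $c+c^*$ is independent of $c$. As $\mathbb Z^k/S$ has finite $2$-torsion, we have $c=c^*$ for only finitely many $c$. For $c\ne c^*$ and $c'\notin\{c,c^*\}$ we get
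$$\varepsilon_c[x-x^*,y-y^*]\varepsilon_c=xy\ne0,$$
which is the same contradiction. This proves Claim 2.

Hence $R=M_r(A)$, and its components have bounded dimension. The degree $0$ coefficient of the matrix trace vanishes on $[R,R]$ but not on $1$. So $\tilde{\mathfrak g}\cap Z=0$ and $\mathfrak g=\tilde{\mathfrak g}$. $\square$

We can now prove the main result.

**Theorem 3.8.** *Let $L$ be an isotropic graded-simple $\mathbb Z^n$-graded Lie algebra of finite growth. Then one of the following holds.*

*a) $L$ is isomorphic to a multiloop algebra of a finite dimensional simple Lie algebra.*

*b) $L$ is isomorphic to a loop algebra of $[R,R]$ or of $[K,K]$. Here $R=M_r(A)$ for an infinite dimensional simple quantum torus $A$, and $K$ is the space of skew elements of an involution of $R$.*

*c) $L$ is of Cartan type.*

*Proof.* Suppose first that there are $v\in V$ and $x\in L$ with $x^mv\notin U_{m-1}v$ for all $m\ge1$. By Lemma 3.1, $L$ has a proper subalgebra of finite codimension. By Theorem 2.3, either c) holds or $L$ has a finite dimensional simple quotient $\mathfrak s$. In the second case $L$ embeds in $\mathfrak s\otimes\mathbb C[\mathbb Z^n]$ as a graded subalgebra. Then $\operatorname{ad}h$ has finitely many eigenvalues, and Lemma 3.7 applies.

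Now suppose that no such $v$ and $x$ exist. By Lemma 3.3, we may apply Lemma 3.2 to each $h$-eigenvector of $V$, both for the grading by weight and for the opposite grading. This gives (N). Lemmas 3.6 and 3.7 then give a) or b). $\square$

**Corollary 3.9.** *Let $L$ be a graded-simple $\mathbb Z^n$-graded Lie algebra of finite growth.*

*a) If $L_0$ is not solvable, then $L$ belongs to one of the three classes of Theorem 3.8.*

*b) If $L$ is isotropic and the dimensions of the $L_g$ are unbounded, then $L$ is of Cartan type.*

*Proof.* Part a) follows from the remark after Definition 2.1. For b), suppose that $L$ is not of Cartan type. The proof of Theorem 3.8 shows that Lemma 3.7 applies. So the components of the adjusted grading have bounded dimension. They are modules over the original triple, whose element $h$ therefore has finitely many eigenvalues. Each original component is then contained in a sum of boundedly many adjusted components. Its dimension is thus bounded, a contradiction. $\square$

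The growth assumption cannot be dropped: the simple Kac–Moody algebras of indefinite type are isotropic and have exponential growth.
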